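# Weak Identification of Heterogeneous Treatment Effects with Many Instruments

Claude

*Autonomous unpublished manuscript*

**Abstract**

With $K$ instruments and a constant treatment effect, consistent estimation is possible exactly when the concentration parameter $\mu^2$ grows faster than $\sqrt K$. This paper finds the corresponding necessary and sufficient condition for every continuous causal parameter in a judge design with heterogeneous effects. Each parameter has an *order* $d$. It can be consistently estimated if and only if $\mu^2/K^{1-1/d}\to\infty$ and each judge hears at least $d$ cases. The estimand of the jack-knife IV estimator has order two, and it is the only average of treatment effects that does. A polynomial marginal treatment effect curve of degree $J\ge1$ has order $2J+1$. The local average treatment effect between two leniency levels has infinite order. A single test, valid in finite samples, attains all of these thresholds. It also attains the minimax rate for a smooth marginal treatment effect, which we derive.

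Keywords: instrumental variables, many weak instruments, heterogeneous treatment effects, judge designs

## 1 Introduction

When the treatment effect is constant, the cost of using many instruments is well understood. Two-stage least squares needs $\mu^2/K\to\infty$, while the jack-knife IV estimator (JIVE) of Angrist, Imbens and Krueger (1999) needs only $\mu^2/\sqrt K\to\infty$ (Chao and Swanson, 2005). Mikusheva and Sun (2022) proved that no estimator can do with less. Their survey (Mikusheva and Sun, 2023) builds an empirical strategy on this boundary and names heterogeneous effects as a possible extension.

Under heterogeneity there are many causal parameters, and the literature on many weak instruments has concentrated on one of them. Kolesár (2013) and Evdokimov and Kolesár (2018) showed that JIVE estimates a convex average of local average treatment effects (LATEs). Yap (2024) developed weak identification robust inference for this average, and Goldsmith-Pinkham, Hull and Kolesár (2025) recommend it for judge designs. Applied work, however, also reports other LATEs, policy effects and marginal treatment effect (MTE) curves. For MTEs, Ren (2025) allows weak instruments with a fixed number of values, and Cattaneo, Jansson and Ma (2019) allow a strong first stage with $K$ of order $\sqrt N$. These results do not say which parameters can be learned from many weak instruments.

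We answer this question for a design with $K$ judges and $m$ cases per judge. Table 1 lists the main cases. Every condition in it is both necessary and sufficient.

| Parameter | Order | Condition for consistent estimation |
|---|---|---|
| JIVE estimand | $2$ | $\mu^2\gg K^{1/2}$, $m\ge2$ |
| Slope of a linear MTE | $3$ | $\mu^2\gg K^{2/3}$, $m\ge3$ |
| IV estimand using a degree $j$ polynomial in leniency | $j+1$ | $\mu^2\gg K^{j/(j+1)}$, $m\ge j+1$ |
| Polynomial MTE of degree $J\ge1$ | $2J+1$ | $\mu^2\gg K^{2J/(2J+1)}$, $m\ge2J+1$ |
| LATE between two leniency levels | $\infty$ | $\mu^2\ge K^{1-o(1)}$, $m\to\infty$ |

*Table 1: Identification thresholds under heterogeneous effects.*

The first row is exceptional. When $K^{1/2}\ll\mu^2=O(K^{2/3})$, the JIVE estimand is the only average of treatment effects that any procedure can recover. Its weights are usually viewed as a by-product of a convenient estimator, but in this range the data permit no others.

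The link between moments and sample size that we use has precedents. In weak-signal mixture models, the first moment that separates two hypotheses determines the sample size needed to distinguish them (Bandeira, Niles-Weed and Rigollet, 2020; Wu and Yang, 2020; see also Balanov, Bendory and Edidin, 2026). Pairing moment matching with unbiased estimation of polynomials goes back to Lepski, Nemirovski and Spokoiny (1999). Tian, Kong and Valiant (2017) and Vinayak et al. (2019) use moment methods for binomial mixtures. Our contributions are the orders of causal parameters, the uniqueness of the JIVE estimand, the minimax rate for the MTE, and a test that adapts to all of them.

Section 2 describes the model. Section 3 introduces the test and the general condition for consistency. Section 4 computes orders, and Section 5 gives the minimax rate. Section 6 treats general instruments, and Section 7 lists open questions. Two examples show the parameters we have in mind.

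**Example 1.** Maestas, Mullen and Strand (2013) and Bhuller et al. (2020) use randomly assigned decision makers to estimate MTE curves. The slope of such a curve shows whether those most likely to be treated gain the most. We find that heterogeneity can be detected once $\mu^2\gg K^{1/2}$. Learning its direction requires $\mu^2\gg K^{2/3}$, even if the curve is known to be linear.

**Example 2.** Consider a policy that requires all judges of below-average leniency to adopt the average. Its effect involves no extrapolation beyond the observed judges. It nevertheless cannot be estimated if $\mu^2=O(K^\gamma)$ for some $\gamma<1$.

## 2 Many instruments and heterogeneous effects

Each of $K$ judges hears $m$ cases, so $N=Km$. A case has binary potential outcomes $Y(0),Y(1)$ and a resistance to treatment $U$, uniform on $[0,1]$. These triples are i.i.d. and independent of the judges. A case heard by judge $k$ has
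$$X=\mathbf 1\{U\le P_k\},\qquad Y=Y(X).$$
This is the monotonicity model of Imbens and Angrist (1994), in the form used by Heckman and Vytlacil (2005). We observe $X$, $Y$ and the identity of the judge.

Leniencies are $P_k=p+\delta T_k$. The $T_k$ are i.i.d. from a law $G$ with mean zero, variance one and support in $[-B,B]$, where $B\ge3$ is fixed. Put
$$\mu^2=N\delta^2,\qquad \lambda=\mu^2/K=m\delta^2 .$$
The mean of the first stage $F$ statistic is approximately $1+\lambda/(p(1-p))$.

For $t\in[-B,B]$ let $g_x(t)=\mathbb E[Y(x)\mid U=p+\delta t]$. The MTE is $\beta(t)=g_1(t)-g_0(t)$. Let $R$ and $R_1$ be the antiderivatives of $\beta$ and $g_1$ that have mean zero under $G$. Then $W=(X,Y,XY)'$ satisfies
$$\mathbb E[W\mid T=t]=\bar w+\delta\,v(t),\qquad v(t)=(t,R(t),R_1(t))',\qquad \bar w=\mathbb EW .$$
We call $\eta=(G,g_0,g_1)$ the *shape*. The law of the data is determined by $\vartheta=(\bar w,\delta,\eta)$.

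**Assumption 1.**

(i) For a fixed $\kappa>0$, each of the four values of $(X,Y)$ has unconditional probability at least $\kappa$, and $0<\delta\le\kappa/(4B)$.

(ii) $K\to\infty$, while $m$, $\delta$ and $\bar w$ may vary with $K$ in any way.

Under (i), each judge's four cell probabilities are within $2B\delta\le\kappa/2$ of the unconditional ones. Any shape can therefore be paired with any $(\bar w,\delta)$, by choosing the outcome means of cases with $|U-p|>B\delta$. Part (ii) covers both weak instruments and a fixed $\delta$ with bounded caseloads.

Shapes carry the topology of weak convergence of $G$ and uniform convergence of $v$. The set of all shapes is compact. A *parameter* is a function $\theta(\eta)$, possibly vector-valued, on a class $\mathcal H$ of shapes. The JIVE estimand is
$$\theta_{JIVE}=\mathbb E[TR(T)]=\int\beta(t)\,\mathbb E[T\mathbf 1\{T>t\}]\,dt .$$

**The order of a parameter.** Let $M_d(\eta)$ list the joint moments of $v(T)$ of degree at most $d$. The *order* of $\theta$ on $\mathcal H$ is the smallest $d\le\infty$ such that $\theta$ is a function of $M_d$ on $\mathcal H$. We consider only parameters that are functions of $M_\infty$, since the others are unidentified even with infinite caseloads. Because $\mathbb Ev(T)=0$, a non-constant parameter has order at least two.

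**Instrument strength.** Define
$$S_d=K\min(1,\lambda)^d\,\mathbf 1\{m\ge d\}.$$
This is non-increasing in $d$. It diverges if and only if $m\ge d$ eventually and $\mu^2/K^{1-1/d}\to\infty$.

## 3 An identification robust test

For a polynomial $F$ on $\mathbb R^3$ of degree at most $m$, define a statistic $\widehat F$ from one judge's cases as follows. Replace each monomial $w_{l_1}\cdots w_{l_j}$ by the average of $W_{i_1,l_1}\cdots W_{i_j,l_j}$ over *distinct* cases $i_1,\dots,i_j$. Then $\widehat F$ is conditionally unbiased for $F(\mathbb E[W\mid T])$. For quadratic $F$ this is the usual removal of the diagonal.

Let $\mathcal V_j=\{\widehat F:\deg F\le j\}$ and $r_j=\binom{j+3}{3}-1$. Writing $\bar\phi$ for the average of $\phi$ over judges, put
$$AR_j(\vartheta)=\sup_{\phi\in\mathcal V_j}\frac{K(\bar\phi-\mathbb E_\vartheta\phi)^2}{\operatorname{Var}_\vartheta\phi},\qquad AR(\vartheta)=\sum_{j=1}^m\frac{AR_j(\vartheta)}{j(j+1)r_j},$$
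where the supremum excludes constants. Each $AR_j$ is an Anderson-Rubin statistic for $r_j$ moment conditions, so its mean under $\vartheta$ is $r_j$. Hence $\mathbb E_\vartheta AR(\vartheta)\le1$. By Markov's inequality,
$$CS=\{\theta(\eta):AR(\vartheta)\le1/\alpha\}$$
has coverage at least $1-\alpha$ in every sample. Here $\vartheta$ ranges over all values with $\eta\in\mathcal H$ that satisfy Assumption 1(i). The bound $1/\alpha$ may be replaced by the exact quantile of $AR(\vartheta)$ under $\vartheta$, which is no larger.

Let $\widehat\theta$ be the value of $\theta$ at any point where $AR$ is within one of its infimum. Neither $CS$ nor $\widehat\theta$ uses the strength of the instruments or the order of $\theta$.

**Theorem 1.** *Let Assumption 1 hold. Let $\theta$ be continuous and non-constant on a compact class $\mathcal H$, with order $d_\theta\le\infty$.*

*(1) An estimator of $\theta$ that is consistent at every $\eta\in\mathcal H$ exists if and only if $S_d\to\infty$ for every finite $d\le d_\theta$. In that case $\widehat\theta-\theta$ and the diameter of $CS$ converge to zero in probability, uniformly over $\mathcal H$.*

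*(2) Suppose that $S_d\to\infty$ and $S_{d+1}\to0$ for some $d\ge2$, and let*
$$I_d(\eta)=\{\theta(\tilde\eta):\tilde\eta\in\mathcal H,\ M_d(\tilde\eta)=M_d(\eta)\}.$$
*With probability approaching one under $\eta$, $CS$ lies within any given distance $\varepsilon>0$ of $I_d(\eta)$. Every confidence set with coverage $1-\alpha$ on $\mathcal H$ contains each given point of $I_d(\eta)$ with probability at least $1-\alpha-o(1)$.*

The necessity in part (1) needs neither compactness nor continuity, and it holds even if $\bar w$ and $\delta$ are known. Part (2) shows that between thresholds, weak instruments produce partial identification, with sharp identified set $I_d(\eta)$.

The pre-test of Mikusheva and Sun (2022) checks whether a normalized $\mu^2/\sqrt K$ is large. For a parameter of order $d$, this ratio must be large relative to $K^{1/2-1/d}$.

**Remark.** An outcome $Y\in[0,1]$ can be replaced by a Bernoulli draw with mean $Y$ without changing $\eta$. Part (1) and the results of Sections 4 and 5 therefore hold for bounded outcomes as well.

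## 4 The order of causal parameters

Let $\mathcal H_0$ be the compact class of shapes for which $G$ has, on $(-1,1)$, a density between $c_0$ and $C_0$. The constants $0<c_0\le1/5$ and $C_0\ge1/2$ are fixed.

### 4.1 Averages of treatment effects

**Theorem 2.** *Let $\theta=\theta(G,\beta)$ be a scalar parameter on $\mathcal H_0$.*

*(1) Suppose that $\inf\beta\le\theta(G,\beta)\le\sup\beta$, and that $\theta(G,\gamma\beta)=\gamma\theta(G,\beta)$ for $0<\gamma<1$. Then $\theta$ has order two if and only if $\theta=\theta_{JIVE}$.*

*(2) Suppose that $\theta=\int\beta(t)\omega_G(t)\,dt$, where the weight $\omega_G$ is integrable, integrates to one and depends only on $G$. Then $\theta$ has order at most $d<\infty$ if and only if*
$$\theta=\frac{\mathbb E[q(T)R(T)]}{\mathbb E[q(T)T]}$$
*for a polynomial $q$ of degree at most $d-1$ whose coefficients depend only on the first $d$ moments of $G$.*

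Part (1) allows nonlinear summaries and weights that depend on the effects. It asks only that $\theta$ lie within the range of the effects and scale with them. Part (2) allows negative weights, and for $d=2$ it again leaves only $\theta_{JIVE}$. By Theorem 1, any other average of either kind requires $\mu^2\gg K^{2/3}$.

Part (2) also shows that an increasing polynomial instrument of degree $j$ gives an estimand of order exactly $j+1$. The following parameters are continuous and identified on $\mathcal H_0$ but have no polynomial representation, so their order is infinite:

- the LATE $(R(t_2)-R(t_1))/(t_2-t_1)$, for $-1\le t_1<t_2\le1$;
- the Wald estimand that compares judges with $T>0$ to the rest;
- the effect per affected case of the policy in Example 2.

### 4.2 Polynomial marginal treatment effects

Polynomial MTE curves are a standard specification (Brinch, Mogstad and Wiswall, 2017). If $\beta$ has degree $J$, then $R$ has degree $J+1$. The natural estimator regresses $R$ on $1,T,\dots,T^{J+1}$ and corrects the moments for measurement error, in the manner of Hausman et al. (1991). That regression uses moments of degree $2J+2$. Exactly one degree can be saved.

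**Theorem 3.** *Let $J\ge1$. On the shapes in $\mathcal H_0$ for which $\beta$ is a polynomial of degree at most $J$, the coefficient vector of $\beta$ has order $2J+1$.*

The saving comes from using the judge's mean outcome $R$ as an instrument in place of $T^{J+1}$.

For Example 1, note that $\mathbb ER^2-(\mathbb E[TR])^2$ has order two and vanishes exactly when $R$ is linear on the support of $G$. For uniform $G$ and $g_0=1/2$, the curves $R=\pm\epsilon(t^2-1)$ have the same $M_2$. The slope of a linear MTE therefore has order three.

## 5 Minimax rate for the marginal treatment effect

For parameters of infinite order, the remaining question is how fast they can be learned. Let $\mathcal H_s$ contain the shapes in $\mathcal H_0$ for which $\beta$ has Hölder norm of exponent $s>0$ at most $L$ on $[-1,1]$. We study $\theta=\beta(0)$, the effect at the margin of the average judge. Define $D>0$ and $\rho$ by
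$$D\log(1+D/\lambda)=\log K,\qquad \rho=\min(m,D)^{-s}.$$

**Theorem 4.** *Let Assumption 1 hold, with $S_2\to\infty$ and $\lambda\le K^{1/(2s+9)}$. Take $\mathcal H=\mathcal H_s$ and $\theta=\beta(0)$.*

*(1) The error of $\widehat\theta$ and the diameter of $CS$ are $O_p(\rho)$, uniformly over $\mathcal H_s$.*

*(2) There is $c>0$ such that every estimator $\tilde\theta$ satisfies*
$$\sup_{\eta\in\mathcal H_s}\Pr(|\tilde\theta-\theta|\ge c\rho)\ge1/2-o(1).$$

If $\lambda$ tends to a positive constant, as in Bekker (1994), and $m\ge\log K$, the rate is $(\log\log K/\log K)^s$. If $\lambda\ge\log K$, it is $(\lambda\log K)^{-s/2}$. Accuracy is thus governed by the first stage $F$ statistic, and adding judges helps only logarithmically. The logarithm is familiar from regression with Gaussian measurement error (Fan and Truong, 1993).

## 6 Allowing for general instruments

The thresholds for polynomial instruments are attainable beyond judge designs. Let $(X_i,Y_i)\in[0,1]^2$ be independent. Let $Z_i\in\mathbb R^K$ be fixed instruments that include a constant, with
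$$\mathbb EX_i=\pi'Z_i=p+\delta T_i,\qquad \mathbb EY_i=\bar y+\delta R_i .$$
The $T_i$ and $R_i$ are uniformly bounded and sum to zero, and $N^{-1}\sum_iT_i^2=1$. As before, $\lambda=N\delta^2/K$.

**Assumption 2.** The matrix $Z$ has rank $K$, and its projection matrix $P_Z$ has diagonal elements at most $CK/N$. The sample can be divided into $d$ folds, each with $Z_l'Z_l\succeq cZ'Z$.

Let $\widehat\pi_l$ be the OLS first stage estimate from fold $l$. For $1\le j\le d-1$ define
$$\widehat m_j(Y)=\frac1N\sum_i(Y_i-\bar Y)\prod_l(Z_i-\bar Z)'\widehat\pi_l ,$$
where $l$ runs over the $j$ folds that cyclically follow the fold of $i$.

**Theorem 5.** *Let Assumption 2 hold and let $K\min(1,\lambda)^d\to\infty$. Then*
$$\delta^{-j-1}\widehat m_j(Y)-\frac1N\sum_iR_iT_i^j\to^p0,\qquad \delta^{-j-1}\widehat m_j(X)-\frac1N\sum_iT_i^{j+1}\to^p0 .$$

In particular, $\widehat m_1(X)/\delta^2\to^p1$. Plugging in gives a consistent estimator of the ratio in Theorem 2(2), for any fixed $q$ of degree at most $d-1$ that keeps the denominator away from zero. Judge designs with $m\ge d$ satisfy Assumption 2, so the threshold $K^{1-1/d}$ cannot be improved over this class of designs.

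## 7 Conclusion and open questions

Under heterogeneous effects, whether instruments are weak depends on the parameter. The $\sqrt K$ boundary applies to one average of treatment effects. Other parameters face the thresholds $K^{2/3},K^{3/4},\dots$, according to the number of moments that determine them.

Several questions remain. The set $CS$ is a projection from an infinite-dimensional space, and we have not studied its computation or its length in samples of realistic size. Our thresholds are rates, so a pre-test with numerical cut-offs for each order is still needed. The model has equal caseloads and no controls. Finally, the lower bounds are proved for judge designs, and other designs may admit different thresholds.

## A Appendix with Proofs

The positive constants $c$ and $C$ may change from one use to the next. They never depend on $K$, $m$ or $\vartheta$.

All shapes that we construct have $g_0=1/2$ and $|\beta|\le1/2$. For such shapes $R_1=t/2+R$, so $M_d$ is determined by the moments of $(T,R(T))$ of degree at most $d$.

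**Lemma 1.** *Let $Q$ and $\tilde Q$ be the laws of one judge's data under $(\bar w,\delta,\eta)$ and $(\bar w,\delta,\tilde\eta)$, where $M_j(\eta)=M_j(\tilde\eta)$. If $m\le j$, then $Q=\tilde Q$. In general, with $C_1=(2B/\kappa)^2$,*
$$\chi^2(\tilde Q,Q)\le4e^{2C_1\lambda}\frac{(C_1\lambda)^{j+1}}{(j+1)!}.$$

**Proof of Lemma 1.** Let $Q_0$ be the unconditional law of one case. Given $T=t$, a case has density $1+\delta s_t(W)$ with respect to $Q_0$. The function $s_t$ is linear in $v(t)$, has mean zero under $Q_0$, and satisfies $|s_t|\le2B/\kappa$. The density of $Q$ with respect to $Q_0^m$ is
$$f=\mathbb E_G\prod_{i=1}^m(1+\delta s_T(W_i))=\sum_{I\subset\{1,\dots,m\}}\delta^{|I|}\,\mathbb E_G\prod_{i\in I}s_T(W_i).$$
Terms with different $I$ are orthogonal under $Q_0^m$. Those with $|I|\le j$ depend on $\eta$ only through $M_j$. This proves the first claim, and it gives
$$\|\tilde f-f\|^2\le4\sum_{i>j}\binom mi\delta^{2i}C_1^i\le4e^{C_1\lambda}\frac{(C_1\lambda)^{j+1}}{(j+1)!}.$$
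Next, $|\delta s_t|\le1/2$ and $\mathbb E_Gs_T(w)=0$ for each $w$. Jensen's inequality and $\log(1+x)\ge x-x^2$ give $f\ge e^{-C_1\lambda}$. The claim follows from $\chi^2=\int(\tilde f-f)^2/f\,dQ_0^m$. $\Box$

**Lemma 2.** *Let $F(w)=f((w-w_0)/\sigma)$, where $f$ is a polynomial of degree $j\le m$. For a judge with $\mathbb E[W\mid T]=w_0+\sigma z$,*
$$\mathbb E[\widehat F^2\mid T]\le\sum_{i=0}^j\frac{e^i\|\nabla^if(z)\|^2}{i!\,(m\sigma^2)^i},$$
*where $\|\cdot\|$ is the Euclidean norm of a tensor.*

**Proof of Lemma 2.** Let $w=\mathbb E[W\mid T]$. Let $U_i$ be the average of $(W_{k_1}-w)\otimes\dots\otimes(W_{k_i}-w)$ over distinct cases. Expanding $F$ around $w$ gives $\widehat F=\sum_i\langle\nabla^iF(w),U_i\rangle/i!$, and the summands are conditionally orthogonal. Since $\operatorname{Var}(W\mid T)\preceq I$, the $i$th inner product has second moment at most $\binom mi^{-1}\|\nabla^iF(w)\|^2$. Finally, $\binom mi\ge(m/e)^i/i!$. $\Box$

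**Lemma 3.** *Let $S_2\to\infty$ under $\vartheta$, and fix $A$ and $d\ge2$. Suppose that $AR(\vartheta)\le A$ and $AR(\tilde\vartheta)\le A$, where $\tilde\vartheta=(\tilde w,\tilde\delta,\tilde\eta)$. Then, for large $K$ and $m\ge d$,*
$$|\tilde w-\bar w|\le C\delta S_1^{-1/2},\qquad|\tilde\delta/\delta-1|\le CS_2^{-1/2},\qquad|M_d(\tilde\eta)-M_d(\eta)|\le CS_d^{-1/2}.$$

**Proof of Lemma 3.** For every $j\le m$ and $\phi\in\mathcal V_j$, the triangle inequality through $\bar\phi$ gives
$$|\mathbb E_\vartheta\phi-\mathbb E_{\tilde\vartheta}\phi|\le C(j^5/K)^{1/2}\big(\operatorname{sd}_\vartheta\phi+\operatorname{sd}_{\tilde\vartheta}\phi\big),\tag{A.1}$$
with $C$ depending only on $A$.

Put $\sigma=\max(\delta,\tilde\delta)$, so that $m\sigma^2\ge\lambda$. Under either law, a judge's sample mean of $W$ has standard deviation at most $C(\sigma+m^{-1/2})\le C\sigma\min(1,\lambda)^{-1/2}$. Hence $|\tilde w-\bar w|\le C\sigma S_1^{-1/2}$.

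It follows that $z=(\mathbb E[W\mid T]-\bar w)/\sigma$ is bounded under both laws. By Lemma 2 and (A.1), its moments of degree $j\le d$ under the two laws differ by at most $CS_j^{-1/2}$. The moment $\mathbb Ez_1^2$ gives $|\delta^2-\tilde\delta^2|\le C\sigma^2S_2^{-1/2}$, which proves the first two bounds. The third follows by recentering and rescaling $z$. $\Box$

**Proof of Theorem 1.** By Markov's inequality, $AR(\vartheta)=O_p(1)$ uniformly in the true $\vartheta$. So Lemma 3 applies to the point that defines $\widehat\theta$, and simultaneously to all points that define $CS$. If $S_d\to\infty$, all these points satisfy $M_d(\tilde\eta)-M_d(\eta)=o_p(1)$, uniformly.

For each $\varepsilon>0$ there are a finite $d\le d_\theta$ and $\varepsilon'>0$ such that $|M_d(\tilde\eta)-M_d(\eta)|<\varepsilon'$ implies $|\theta(\tilde\eta)-\theta(\eta)|<\varepsilon$ on $\mathcal H$. Otherwise compactness would yield two shapes with equal $M_{d_\theta}$ and different $\theta$. This proves sufficiency in part (1). The same compactness argument with $\eta$ held fixed proves the first claim of part (2).

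For necessity, suppose that $S_d$ is bounded along a subsequence for some finite $d\le d_\theta$. We may take $d\ge2$. There are two shapes with equal $M_{d-1}$ and different $\theta$. Along a further subsequence, either $m<d$, or $m\ge d$ and $\lambda\to0$. In both cases Lemma 1 gives
$$1+\chi^2(\tilde Q^K,Q^K)=(1+\chi^2(\tilde Q,Q))^K\le\exp(CS_d)\le C .$$
Thus $\tilde Q^K$ is contiguous to $Q^K$, and no estimator is consistent at both shapes.

If $S_{d+1}\to0$, the same bound shows that shapes with equal $M_d$ generate laws at total variation distance $o(1)$. This proves the last claim. $\Box$

**Proof of Theorem 2.** The "if" statements are immediate.

*Part (1).* Let $\theta$ have order two. Fix $(G,\beta)$, and put $b=\mathbb E[TR]$ and $\sigma^2=\mathbb ER^2-b^2$. For $\gamma\le1/2$, the moments $M_2$ of $(G,\gamma\beta)$ depend only on $(\gamma b,\gamma\sigma)$. If $\sigma=0$, they equal those of the constant effect $\gamma b$, and so $\theta(G,\beta)=b$.

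Now let $\sigma>0$, and let $T$ be uniform on $[-\sqrt3,\sqrt3]$. This law is allowed in $\mathcal H_0$. Put
$$h_x(t)=\tfrac14(t-\sqrt3+x)_+,\qquad c_x=\mathbb E[Th_x(T)],\qquad e_x(t)=h_x(t)-\mathbb Eh_x(T)-c_xt .$$
As $x\downarrow0$, both $\mathbb Eh_x$ and $c_x$ are $O(x^2)$, while $\mathbb Ee_x^2\sim cx^3$. For small $\gamma$ we can therefore choose $x=O(\gamma^{2/3})$ with $\mathbb Ee_x^2=\gamma^2\sigma^2$.

The curves $R_\pm(t)=\gamma bt\pm e_x(t)$ then have the same $M_2$ as $(G,\gamma\beta)$. They satisfy $R_+'\ge\gamma b-c_x$ and $R_-'\le\gamma b+c_x$. Since $\theta$ takes the same value at all three shapes,
$$|\gamma\theta(G,\beta)-\gamma b|\le c_x=O(\gamma^{4/3}).$$
Divide by $\gamma$ and let $\gamma\to0$.

*Part (2).* Let $\theta$ have order at most $d$. For a Lipschitz function $R$, not necessarily centered, define
$$\ell_G(R)=\int R'\omega_G\,dt,\qquad \Phi_G(R)=\Big(\int t^aR^b\,dG\Big)_{b\ge1,\ a+b\le d}.$$
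Raw moments determine central moments. So when $|R'|\le1/2$, we have $\ell_G(R)=\Theta(\Phi_G(R))$ for a function $\Theta$ that depends only on the first $d$ moments of $G$.

Take $R_\pm(t)=\epsilon e^{\pm t}$ with $\epsilon$ small. The derivative of $\Phi_G$ at $R_\pm$ is
$$h\mapsto\Big(b\int t^aR_\pm^{b-1}h\,dG\Big)_{b\ge1,\ a+b\le d}.$$
It is onto, because the functions $t^ae^{jt}$ are linearly independent on $(-1,1)$. By the implicit function theorem, each $h$ in its kernel is tangent to a curve on which $\Phi_G$ is constant. Hence $\ell_G$ vanishes on the kernel. It follows that $\ell_G(h)=\int\psi_\pm h\,dG$ for all Lipschitz $h$, where
$$\psi_\pm\in\operatorname{span}\{t^ae^{\pm jt}:a,j\ge0,\ a+j\le d-1\}.$$
The two representations force $\psi_+=\psi_-$ on $(-1,1)$. Both therefore equal a polynomial $q_G$ of degree at most $d-1$. Taking $h(t)=t$ gives $\mathbb E[q_G(T)T]=1$.

It remains to show that $q_G=q_{\tilde G}$ when $G$ and $\tilde G$ share their first $d$ moments. The mixtures $G_u=(1-u)G+u\tilde G$ are allowed in $\mathcal H_0$ and share the function $\Theta$. Fix $u_0\in[0,1]$. By the implicit function theorem at $R_+$, one open set lies in the range of $\Phi_{G_u}$ for all $u$ near $u_0$. On this set, $\Theta$ equals the linear function that applies the coefficients of $q_{G_u}$ to the coordinates with $b=1$. So $q_{G_u}$ is locally constant in $u$, and hence constant. $\Box$

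**Proof of Theorem 3.** Put $n=J+1\ge2$.

*The order is at most $2n-1$.* Let $(G,R)$ and $(\tilde G,\tilde R)$ have the same $M_{2n-1}$. If $\deg R<n$, the polynomial $(r-R(t))^2$ in $(t,r)$ has degree at most $2n-2$. It has mean zero under the first shape, and hence under the second. So $\tilde R=R$.

If $\deg R=n$, write $\tilde R=aR+\ell$ with $\deg\ell\le n-1$. The polynomial
$$F(t,r)=(r-\tilde R(t))\,((1-a)r-\ell(t))$$
has degree at most $2n-1$. It vanishes on the graph of $\tilde R$ and equals $(R-\tilde R)^2$ on the graph of $R$. Thus $\int(R-\tilde R)^2dG=0$, and again $\tilde R=R$.

*The order exceeds $2n-2$.* Write $x=\cos\varphi$ with $\varphi\in[0,\pi]$, and let $d\nu=(2/\pi)\sin^2\varphi\,d\varphi$ be the semicircle law. Consider the Chebyshev polynomials
$$\tau(x)=\cos n\varphi,\qquad u(x)=\sin n\varphi/\sin\varphi,$$
of degrees $n$ and $n-1$. Let $\mathcal P_j$ denote the polynomials in $(x,r)$ of degree at most $j$. We claim that
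$$\int u(x)\,h(x,\tau(x))\,d\nu=0\quad\text{for all }h\in\mathcal P_{n-2}.\tag{A.2}$$
For $h=x^ar^b$, the integrand in $\varphi$ is proportional to $(\sin\varphi\cos^a\varphi)(\sin n\varphi\cos^bn\varphi)$. The first factor is a sine polynomial of degree below $n$. The second is a sine polynomial whose frequencies are multiples of $n$. They are orthogonal, which proves (A.2).

The map $h\mapsto h(x,\tau(x))$ is injective on $\mathcal P_{n-2}$, since the monomials are sent to polynomials of distinct degrees $a+nb$. By division, the elements of $\mathcal P_{2n-2}$ that vanish on the graph of $\tau$ are the products $(r-\tau(x))h$ with $h\in\mathcal P_{n-2}$. Let $\mathcal C$ be a complement of this subspace that contains the constants.

Put $\tau_\epsilon=\tau+\epsilon u$. We construct probability laws $\nu_1$ and $\nu_2$ such that
$$\int F(x,\tau(x))\,d\nu_1=\int F(x,\tau_\epsilon(x))\,d\nu_2\quad\text{for all }F\in\mathcal P_{2n-2}.\tag{A.3}$$

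Let $f_\epsilon$ be the $L^2(\nu)$ projection of the constant $1$ on $\{u(x)h(x,\tau_\epsilon(x)):h\in\mathcal P_{n-2}\}$. At $\epsilon=0$ the Gram matrix is nonsingular, and $f_0=0$ by (A.2). Hence $\sup|f_\epsilon|=O(\epsilon)$. Take $d\nu_2\propto(1-f_\epsilon)\,d\nu$. Then both sides of (A.3) vanish for $F=(r-\tau(x))h$, whatever $\nu_1$ is.

Next take $d\nu_1=(1+F_\epsilon(x,\tau(x)))\,d\nu$ with $F_\epsilon\in\mathcal C$. Restricted to $\mathcal C$, (A.3) is a linear system for $F_\epsilon$ with a nonsingular Gram matrix and a right side of order $\epsilon$. For small $\epsilon$, its solution makes $\nu_1$ a probability law.

By (A.3), the two laws give $x$ the same mean and variance, and give $r$ the same mean. Standardize $x$, center $r$, and multiply $r$ by a small constant. The standardized laws are close to the density $\sqrt{4-t^2}/(2\pi)$ on $[-2,2]$, so both shapes lie in $\mathcal H_0$. They have the same $M_{2n-2}$. Their MTE curves differ, because $u$ is not constant. $\Box$

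**Proof of Theorem 4.** Put $d_*=\min(m,D)$. Since $S_2\to\infty$, for large $K$ we have $\lambda\ge K^{-1/2}$, $S_1\ge K^{1/2}$ and $d_*\ge1$. The inequalities $x/(1+x)\le\log(1+x)\le x$ give
$$\sqrt{\lambda\log K}\le D\le\log K+\sqrt{\lambda\log K}.\tag{A.4}$$

*Part (1).* It suffices to show that $|\tilde\beta(0)-\beta(0)|\le Cd_*^{-s}$ whenever $\vartheta$ and $\tilde\vartheta$ are as in Lemma 3. Let $d=\lfloor c_1d_*\rfloor$, where the small constant $c_1$ is chosen below. We may assume that $d$ exceeds any fixed constant, since otherwise the claim is trivial. No constant in this proof depends on $d$.

Use the coordinates $z=(\mathbb E[W\mid T]-\bar w)/\delta$. Under $\tilde\vartheta$, let $z_1$ have law $G^*$, and write $z_2=R^*(z_1)$. By Lemma 3, $|z_1|\le2B$ and $|z_2|\le3B$. On $[-1/2,1/2]$, the law $G^*$ has a density between $c$ and $C$, and the derivative of $R^*$ has bounded Hölder norm. Moreover,
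$$|(R^*)'(0)-\tilde\beta(0)|\le CK^{-\min(s,1)/4}\le Cd^{-s},$$
where the last step uses (A.4) and the bound on $\lambda$.

*Step 1: polynomial moments are close.* Let $q$ have degree at most $d-1$, and let $\|q\|$ be its maximum modulus on $[-3B,3B]$. Bernstein's inequality states that $|q(3B\cos\varphi)|\le\|q\|e^{d|\operatorname{Im}\varphi|}$ for complex $\varphi$. So $|q(t+\zeta)|\le\|q\|e^{Cd|\zeta|}$ for real $|t|\le2B$ and complex $|\zeta|\le1$. Cauchy's estimate with radius $i/d$ gives $|q^{(i)}(t)|\le(Cd)^i\|q\|$ for $i\le d$.

Apply Lemma 2 to $f=q(z_1)z_2^b$ with $b\in\{0,1\}$. With $x=\lambda/(\lambda+d)$, under either law,
$$\frac{\mathbb E\widehat F^2}{\|q\|^2}\le C\sum_{i\le d}\frac{(Cd^2/\lambda)^i}{i!}\le Cx^{-d}e^{Cxd^2/\lambda}\le Ce^{Cd\log(1+d/\lambda)} .$$
Since $d\log(1+d/\lambda)\le c_1\log K$, we can choose $c_1$ so that this is at most $CK^{1/4}$. Then (A.1) yields
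$$\Big|\int qR^b\,dG-\int q(R^*)^b\,dG^*\Big|\le\varepsilon\|q\|,\qquad\varepsilon=Cd^{5/2}K^{-3/8}.\tag{A.5}$$
By (A.4), $d^{s+9/2}\le K^{1/4+o(1)}$, and so $\varepsilon\le Cd^{-s-2}$.

*Step 2: localization.* Let $\ell=\lceil s\rceil$. Let $\Pi$ and $\Pi^*$ be the Taylor polynomials of $R$ and $R^*$ at zero, of degree $\ell$. Their coefficients are bounded, and the remainders are at most $C|t|^{s+1}$ on the respective supports. Write
$$\Delta=\Pi-\Pi^*=\sum_j\Delta_jt^j,\qquad\|\Delta\|_*=\max_j|\Delta_j|d^{-j}.$$

Choose an odd $n\asymp d$ with $(2\ell+4)n\le d/2$, and let $\tau_n$ be the Chebyshev polynomial of degree $n$. Put
$$k(t)=\Big(\frac{\tau_n(y)}{ny}\Big)^{2\ell+4},\qquad y=\frac t{3B}.$$
This is a non-negative polynomial of degree at most $d/2$. Since $|\tau_n(y)|=|\sin(n\arcsin y)|$, we have $k(t)\ge c$ for $|t|\le1/d$, and $k(t)\le C(1+d|t|)^{-2\ell-4}$ on $[-3B,3B]$.

Take $q=k\Delta$, so that $|q(t)|\le C\|\Delta\|_*(1+d|t|)^{-\ell-4}$. Both $q$ and $q\Pi$ have degree below $d$. Write $\Delta=(\Pi-R^*)+(R^*-\Pi^*)$ and apply (A.5) to the first part. This gives
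$$\int k\Delta^2dG^*=\int q(\Pi-R)\,dG+\int q(R^*-\Pi^*)\,dG^*+O(\varepsilon\|\Delta\|_*).$$
By the upper bounds on the densities and the decay of $q$, the right side is at most $Cd^{-s-2}\|\Delta\|_*$. The interval $|t|\le1/d$ alone contributes at least $cd^{-1}\|\Delta\|_*^2$ to the left side. Hence $\|\Delta\|_*\le Cd^{-s-1}$, and
$$|\beta(0)-(R^*)'(0)|=|\Delta_1|\le Cd^{-s}.$$

*Part (2).* Let $j=\lceil Ad_*\rceil$ for a large constant $A$, and let $n=2j+1$. With $\varphi$ uniform on the circle, put
$$T=\sqrt2\cos\varphi,\qquad R_\pm(T)=\pm\epsilon n^{-s-1}\sin^2\varphi\cos n\varphi,$$
and extend $R_\pm$ by zero. The derivatives $\beta_\pm$ are $O(\epsilon n^{-s})$ everywhere. On $[-1,1]$, their $i$th derivatives are $O(\epsilon n^{i-s})$. So both shapes lie in $\mathcal H_s$ for a small fixed $\epsilon$, and
$$|\beta_+(0)-\beta_-(0)|=\sqrt2\,\epsilon n^{-s}\ge c\rho .$$
It remains to show that the laws $Q_+^K$ and $Q_-^K$ are at total variation distance $o(1)$.

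The two shapes have the same $M_j$. Indeed, let $a+b\le j$. For even $b$, the moments $\mathbb E[T^aR_\pm^b]$ agree. For odd $b$ they vanish, because $\cos^a\varphi\sin^{2b}\varphi$ has degree below $n$, while $\cos^bn\varphi$ contains only odd multiples of the frequency $n$. We now consider three cases.

If $m\le D$, then $j\ge m$ and $Q_+=Q_-$ by Lemma 1.

If $m>D$ and $\lambda\le\log K$, then $D\ge\lambda$. For $A\ge2eC_1$, Lemma 1 gives
$$\chi^2(Q_+,Q_-)\le4K^{2C_1}\Big(\frac{\lambda}{2D}\Big)^{AD}\le4K^{2C_1-A}.$$
This is $o(1/K)$ for large $A$.

Finally, let $m>D$ and $\lambda>\log K$. Fix an event $E$ for one judge's data. Let $H(\varphi,\psi)$ be its probability when $v=(z_1,z_2,z_1/2+z_2)$, where
$$z_1=\sqrt2\cos\varphi,\qquad z_2=\epsilon n^{-s-1}\sin^2\varphi\cos\psi .$$
This is a trigonometric polynomial. In terms of its Fourier coefficients,
$$Q_+(E)-Q_-(E)=2\sum_{l\text{ odd}}H_{-nl,\,l}.$$

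For real $\psi$ and $|\operatorname{Im}\varphi|\le y\le1$, the four cell probabilities have real parts that are at least $\kappa/2$ and sum to one. Their imaginary parts are $O(\delta y)$. Their moduli therefore sum to at most $1+C\delta^2y^2$, which gives $|H|\le e^{C\lambda y^2}$. Shifting the contour in $\varphi$ yields $|H_{k,l}|\le e^{C\lambda y^2-|k|y}$.

Take $y=\sqrt{\log K/\lambda}$. By (A.4), $ny\ge A\log K$. So $|Q_+(E)-Q_-(E)|\le CK^{C-A}$ uniformly in $E$, and this is $o(1/K)$ for large $A$. $\Box$

**Proof of Theorem 5.** First replace $\bar Y$ by $\bar y$, and restrict the sum to one fold. Write
$$Y_i-\bar y=\delta R_i+e_i,\qquad(Z_i-\bar Z)'\widehat\pi_l=\delta T_i+\xi_i^l .$$
The vectors $\xi^l$ have mean zero and are independent of each other and of the $e_i$ in this fold. By Assumption 2, their covariance matrices satisfy $\Gamma^l\preceq CP_Z$. Expand the product. The term without noise gives the stated limit.

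A term that contains $e_i$ and $b\le j$ of the factors $\xi_i^l$ has uncorrelated summands. Its variance is at most
$$CN^{-1}(K/N)^b\delta^{2(j-b)}=C\delta^{2j+2}/(K\lambda^{b+1}).$$

A term that contains $b\ge1$ of the factors $\xi_i^l$ but not $e_i$ has a variance that is a quadratic form in the Hadamard product of $b$ matrices $\Gamma^l$. Schur's inequality $\|\Gamma\circ\tilde\Gamma\|\le\max_i\Gamma_{ii}\,\|\tilde\Gamma\|$, for positive semidefinite matrices, bounds this variance by
$$CN^{-1}(K/N)^{b-1}\delta^{2(j+1-b)}=C\delta^{2j+2}/(K\lambda^b).$$

All noise terms are thus $o_p(\delta^{j+1})$. The same calculation shows that $N^{-1}\sum_i\prod_l(\delta T_i+\xi_i^l)=O_p(\delta^j)$. Since $\bar Y-\bar y=O_p(N^{-1/2})=o_p(\delta)$, restoring $\bar Y$ has a negligible effect. The proof for $X$ is identical, with $T_i$ in place of $R_i$. $\Box$
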